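\documentclass[11pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{transfer}{Transfer theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\title{Three-space needs nine colors\\ and four-space needs fourteen}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that every finite proper coloring of the unit-distance graph of $\R^d$, $d\ge2$, can be replaced, without adding colors, by a proper coloring that is Lebesgue measurable and locally constant on a dense open set. We then show that such a coloring has at least $d(d+3)/2$ colors. Hence $\chi(\R^3)\ge9$ and $\chi(\R^4)\ge14$. The best previous lower bounds were $7$ and $11$, even for measurable colorings.
\end{abstract}

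\section{Introduction}

A subset of $\R^d$ is \emph{independent} if it contains no two points at distance $1$. A coloring is \emph{proper} if its classes are independent. Let $\chi(\R^d)$ be the least number of colors in a proper coloring, and $\chi_m(\R^d)$ the least number when the classes must be Lebesgue measurable.

\subsection*{Previous results}

The following theorem was proved in 2026.

\begin{transfer}
Let $d\ge2$. If $\R^d$ has a proper $k$-coloring, then it has a proper Lebesgue-measurable $k$-coloring. Thus $\chi(\R^d)=\chi_m(\R^d)$.
\end{transfer}

For $d\ge4$ it is due to Davies \cite[Theorem~1.1]{Davies}. For $d=3$ it is the main theorem of Koshelev, Kupavskii and Voronov \cite[Theorem~1.1]{KKV}, whose proof uses a rigidity theorem of OpenAI \cite{OpenAI}. For $d=2$ it follows from \cite[Theorem~1.3]{OpenAI} and \cite[Lemma~7.1]{KKV}.

In dimension three, transferring the measurable bound of de Oliveira Filho and Vallentin \cite{OV} gives $\chi(\R^3)\ge7$ \cite{KKV}. This improved Nechushtan's bound $6$ \cite{Nech}. The best upper bound is $15$ \cite{Coulson,RT}. In dimension four, transferring the bound of DeCorte, de Oliveira Filho and Vallentin \cite{DOV} gives $\chi(\R^4)\ge11$ \cite{Davies}. The bounds $7$ and $11$ both come from estimates for the density of a single color class.

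\subsection*{New results}

We first strengthen the conclusion of the transfer theorem.

\begin{theorem}\label{thm:regular}
Let $d\ge2$. If $\R^d$ has a proper $k$-coloring, then it has a proper $k$-coloring that is Lebesgue measurable and locally constant on a dense open set. In particular, the classes can be chosen to be measurable and to have the Baire property at the same time.
\end{theorem}

This makes topological methods available, and they give better lower bounds.

\begin{theorem}\label{thm:bound}
For every $d\ge2$ we have $\chi(\R^d)=\chi_m(\R^d)\ge d(d+3)/2$. In particular,
\[
 \chi(\R^3)\ge9\qquad\text{and}\qquad\chi(\R^4)\ge14 .
\]
\end{theorem}

The numerical bound is new for $d=3$ and $d=4$. Better bounds are known for $d=2$ \cite{OpenAI} and for $d\ge5$ \cite{Davies}. By the de Bruijn--Erd\H os theorem \cite{dBE}, there are finite unit-distance graphs of chromatic number $9$ in $\R^3$ and $14$ in $\R^4$. Our proof does not exhibit them.

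The transfer theorem is used only to obtain a measurable coloring to start from. The inequality $\chi_m(\R^d)\ge d(d+3)/2$ is proved below from classical results alone, with no computer calculation.

\subsection*{Outline and sources of ideas}

In Section~\ref{sec:open} we show that any one class of a measurable coloring can be made open, provided that the other classes are first enlarged as far as possible. A maximality argument then gives $k$ open independent sets with dense union.

In Sections~\ref{sec:top} and~\ref{sec:bound} we work with the closures of these sets. For $d=3$ the count is as follows. Three of the closures share a continuum, and this excludes their three colors from a hemisphere. On that hemisphere we find a regular unit triangle whose vertices carry three, two and one further colors. The total is $3+3+2+1=9$.

Several ingredients have predecessors. The use of density points goes back to Falconer \cite{Falconer}. Lemma~\ref{lem:key} produces a point with a neighbor of every color. Cherkashin and Voronov \cite[Section~4]{CV} use such a contradiction on spheres when the number of colors involved is at most the dimension; here measurability removes that restriction. The weak-limit argument in Lemma~\ref{lem:limit} is of a known type \cite{Bukh,DP}. The extension of a coloring over a null set is a form of \cite[Lemma~B.1]{Davies} and \cite[Lemma~7.1]{KKV}. The exclusion regions $\Delta(K)$ appear in the plane in \cite{SV,OpenAI}. Finding a point where many colors meet and then passing to a sphere of neighbors is the strategy used for the slices $\R^3\times[0,\varepsilon]^6$ in \cite{CKSV}.

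\section{From measurable sets to open sets}\label{sec:open}

Fix $d\ge2$. Let $S(x)$ be the unit sphere centered at $x$, put $S=S(0)$, and let $\sigma$ be the uniform probability measure on $S$. For Borel sets $A,B\subset\R^d$ put
\[
 \nu_B(z)=\sigma\{u\in S: z+u\in B\},\qquad e(A,B)=\int_A\nu_B(z)\,dz .
\]
By Tonelli's theorem, $e$ is symmetric and is unchanged when $A$ or $B$ is modified on a null set. Call $B$ \emph{weakly independent} if $e(B,B)=0$. A \emph{weak coloring} is a tuple $(B_1,\dots,B_k)$ of weakly independent Borel sets whose union is conull. The sets are allowed to overlap. A proper measurable coloring gives a weak coloring: take a Borel subset of full measure in each class.

Let $B^*$ be the set of points at which $B$ has Lebesgue density $1$. It is a Borel set that differs from $B$ by a null set. Every open set that meets the closure $\overline{B^*}$ meets $B^*$ in positive measure. We write $A\subset_{ae}B$ if $A\setminus B$ is null. If $U$ is open and $U\subset_{ae}B$, then $U\subset B^*$.

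\begin{lemma}\label{lem:density}
If $B$ is weakly independent, then $B^*$ is independent.
\end{lemma}

\begin{proof}
Suppose $x,x+u\in B^*$ with $u\in S$. Choose a ball $U$ about $x$ such that $B$ fills more than $3/4$ of both $U$ and $U+u$. For all $u'\in S$ close to $u$, the set $B$ fills more than half of $U+u'$, so $U\cap B\cap(B-u')$ has positive measure. Integrating over $u'$ gives $e(B,B)>0$.
\end{proof}

The next lemma is the key step. Its conclusion concerns the \emph{closure} of a color class.

\begin{lemma}\label{lem:key}
Let $(B_1,\dots,B_k)$ be a weak coloring, and fix $i$. For almost every $z\in\R^d$,
\[
 \nu_{B_j}(z)>0\ \text{ for all } j\ne i
 \qquad\Longrightarrow\qquad S(z)\cap\overline{B_i^*}=\varnothing .
\]
\end{lemma}

\begin{proof}
Call $u\in S$ \emph{$j$-good for $z$} if the set $\{s\in\R: z+su\in B_j^*\}$ has density $1$ at $s=1$. This is a Borel condition on $(z,u)$. Fix $u$ and apply the one-dimensional density theorem on the lines parallel to $u$. It shows that $u$ is $j$-good for almost every $z$ with $z+u\in B_j$. By Fubini's theorem, almost every $z$ therefore has the following property: for each $j$, $\sigma$-almost every $u$ with $z+u\in B_j$ is $j$-good for $z$.

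Fix such a $z$ with $\nu_{B_j}(z)>0$ for all $j\neq i$, and suppose that $y\in S(z)\cap\overline{B_i^*}$. Since $\sigma$ has no atoms, for each $j\ne i$ there is a $j$-good vector $u_j\ne\pm(z-y)$. The set
\[
 N_j=\{s\in\R: z+su_j\notin B_j^*\}
\]
has density $0$ at $s=1$. Choose a unit vector $v\perp z-y$ with $v\cdot u_j\ne0$ for all $j\ne i$. This is possible because each $j$ rules out only a proper subspace of $(z-y)^\perp$. The curve
\[
 \gamma(t)=y+(\cos t)(z-y)+(\sin t)\,v
\]
lies on $S(y)$, and $\gamma(0)=z$.

For $(t,h)$ near the origin of $\R\times\R^d$, write $w=\gamma(t)+h-z$ and put
\[
 s_j(t,h)=w\cdot u_j+\sqrt{1-|w|^2+(w\cdot u_j)^2}.
\]
The point $z+s_j(t,h)u_j$ is at distance exactly $1$ from $\gamma(t)+h$. The function $s_j$ is smooth, with $s_j(0,0)=1$ and $\partial_ts_j(0,0)=v\cdot u_j\neq0$. Hence there is $c>0$ such that, near the origin and for all $j\ne i$,
\[
 |\partial_ts_j(t,h)|\ge c,\qquad |s_j(t,h)-1|\le2(|t|+|h|).
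\]
Let $\lambda$ be Lebesgue measure on $\R$. For small $r>0$ and all $|h|<r$ it follows that
\begin{equation}\label{eq:bad}
 \lambda\{t\in(-r,r): s_j(t,h)\in N_j\}\le c^{-1}\lambda\bigl(N_j\cap[1-4r,1+4r]\bigr).
\end{equation}
The right side is $o(r)$. Fix $r$ so small that it is less than $r/k$ for every $j\ne i$.

Since $y\in\overline{B_i^*}$, the set of $h$ with $|h|<r$ and $y+h\in B_i^*$ has positive measure. The set $B_1^*\cup\dots\cup B_k^*$ is conull, so by Fubini's theorem, for almost every $h$ it contains $\gamma(t)+h$ for almost every $t$. Choose $h$ with both properties. By \eqref{eq:bad} there is $t\in(-r,r)$ such that
\[
 x:=\gamma(t)+h\in B_1^*\cup\dots\cup B_k^*
 \qquad\text{and}\qquad s_j(t,h)\notin N_j\ \text{ for all }j\ne i.
\]
Now $x$ is at distance $1$ from $y+h\in B_i^*$, and from $z+s_j(t,h)u_j\in B_j^*$ for every $j\ne i$. By Lemma~\ref{lem:density}, $x$ lies in none of $B_1^*,\dots,B_k^*$. This is a contradiction.
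\end{proof}

A weak coloring $(B_1,\dots,B_k)$ \emph{extends} a tuple $(O_1,\dots,O_k)$ of open sets if $O_j\subset_{ae}B_j$ for all $j$. The tuple is then called \emph{extendable}. In this case $O_j\subset B_j^*$, so each $O_j$ is independent.

\begin{lemma}\label{lem:one}
If $(O_1,\dots,O_k)$ is extendable, then for each $i$ it is extended by a weak coloring whose $i$th set is open.
\end{lemma}

\begin{proof}
We first show that every weakly independent set is contained in a weakly independent set $B$ such that
\begin{equation}\label{eq:sat}
 \nu_B(z)>0\quad\text{for every }z\notin B.
\end{equation}
Cover $\R^d$ by cubes $Q_1,Q_2,\dots$ of diameter less than $1$. At step $n$, add to the current set $A$ the Borel set $Z=\{z\in Q_n:\nu_A(z)=0\}$. Weak independence is preserved, since $e(Z,A)=e(Z,Z)=0$. The increasing union is weakly independent by monotone convergence, and it satisfies \eqref{eq:sat}.

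We may therefore take a weak coloring $(B_1,\dots,B_k)$ that extends the tuple and all of whose sets satisfy \eqref{eq:sat}. Consider the open set
\[
 O=\{z: S(z)\cap\overline{B_i^*}=\varnothing\}.
\]
We check that $B_i$ can be replaced by $O$.

First, $e(O,B_i)=e(O,B_i^*)=0$. Thus $\nu_{B_i}=0$ almost everywhere on $O$, and \eqref{eq:sat} gives $O\subset_{ae}B_i$. So $O$ is weakly independent.

Second, by \eqref{eq:sat} and Lemma~\ref{lem:key}, almost every point outside $\bigcup_{j\ne i}B_j$ lies in $O$. So the union remains conull.

Third, $O_i\subset B_i^*$, so the open set $O_i+S$ misses $B_i^*$ by Lemma~\ref{lem:density}. It therefore misses $\overline{B_i^*}$, which says that $O_i\subset O$.
\end{proof}

\begin{lemma}\label{lem:limit}
The coordinatewise union of an increasing sequence of extendable tuples is extendable.
\end{lemma}

\begin{proof}
Let $(O_1,\dots,O_k)$ be the union, and let $(B_1^n,\dots,B_k^n)$ extend the $n$th tuple. Pass to a subsequence along which each $\one_{B_i^n}$ converges weak-$*$ in $L^\infty(\R^d)$ to a Borel function $g_i$ with values in $[0,1]$. Then $\sum_ig_i\ge1$ almost everywhere, and $g_i=1$ almost everywhere on $O_i$. It remains to show that $\{g_i>0\}$ is weakly independent.

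Fix a ball $U$, and put $f_n=\one_{B_i^n\cap U}$ and $f=g_i\one_U$. The Fourier transforms $\widehat{f_n}$ converge to $\widehat f$ pointwise, and they are bounded in both $L^\infty$ and $L^2$. Since $d\ge2$, we have $\widehat\sigma(\xi)\to0$ as $|\xi|\to\infty$. Use dominated convergence on a large frequency ball and this decay outside it. With Plancherel's theorem we get
\[
 \iint f(x)f(x+u)\,d\sigma(u)\,dx=\int|\widehat f|^2\,\widehat\sigma
 =\lim_n\int|\widehat{f_n}|^2\,\widehat\sigma
 =\lim_n e(B_i^n\cap U,B_i^n\cap U)=0 .
\]
As $U$ is arbitrary, $\{g_i>0\}$ is weakly independent.
\end{proof}

\begin{proposition}\label{prop:dense}
If $\R^d$ has a weak coloring with $k$ sets, then there is an extendable tuple $(O_1,\dots,O_k)$ with dense union. In particular, there are $k$ open independent sets with dense union.
\end{proposition}

\begin{proof}
Enumerate the pairs $(U,i)$, where $U$ is an open ball with rational center and radius and $1\le i\le k$. Start with the tuple of empty sets. At the step for $(U,i)$, add $U$ to the $i$th set if the resulting tuple is extendable. By Lemma~\ref{lem:limit}, the limiting tuple $(O_1,\dots,O_k)$ is extendable. It is also maximal: if adding an open set $V$ to $O_i$ gives an extendable tuple, then every rational ball in $V$ was accepted at its step, so $V\subset O_i$.

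Fix $i$. We claim that the open set $O_i\cup(O_i+S)$ is dense. By Lemma~\ref{lem:one}, some weak coloring extending the tuple has an open $i$th set. By maximality this set is contained in $O_i$. Let $U$ be an open ball of diameter less than $1$ that misses $O_i+S$. Then $O_i\cup U$ is independent, so it can replace the $i$th set of this weak coloring. By maximality $U\subset O_i$. This proves the claim.

Consequently $G=\bigcap_i\bigl(O_i\cup(O_i+S)\bigr)$ is dense. Let $(B_1,\dots,B_k)$ extend the tuple. Each $O_i+S$ misses $B_i^*$, so the open set $\bigcap_i(O_i+S)$ is null and hence empty. It follows that $G\subset\bigcup_iO_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
By the transfer theorem and Proposition~\ref{prop:dense}, some weak coloring $(B_1,\dots,B_k)$ extends a tuple $(O_1,\dots,O_k)$ with dense union. The open sets $U_i=O_i\setminus\bigcup_{j<i}\overline{O_j}$ are disjoint. Their union $U$ is dense, because the boundaries of the $O_j$ are nowhere dense. The sets
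\[
 A_i=U_i\cup\Bigl(B_i\setminus\Bigl(U\cup\bigcup_{j<i}B_j\Bigr)\Bigr)
\]
are disjoint and form a weak coloring. Hence the sets $A_i^*\supset U_i$ are disjoint and independent, and their union is conull.

Let $\mathcal U$ be an ultrafilter on $\R^d$ containing every Borel set of density $1$ at the origin. For each $x$, exactly one of the sets $A_i^*-x$ belongs to $\mathcal U$. Let $c(x)$ be its index. If $c(x)=c(y)=i$, then $x+h$ and $y+h$ lie in $A_i^*$ for some $h$, so $|x-y|\ne1$. Thus $c$ is proper. Also $c=i$ on $A_i^*$, so $c$ is Lebesgue measurable and is locally constant on $U$.
\end{proof}

\section{Continua shared by many colors}\label{sec:top}

A \emph{continuum} here means a compact connected set with more than one point. We use the following classical facts.

\begin{itemize}
\item \emph{Jung's theorem} \cite{Jung}. A subset of $\R^m$ of diameter at most $1$ lies in a closed ball of radius $\sqrt{m/(2m+2)}$. This radius is less than $1/\sqrt2$.
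\item \emph{Browder's theorem} \cite{Browder,Solan}. Let $D\subset\R^m$ be a closed ball and let $f\colon D\times[0,1]\to D$ be continuous. Then $\{(x,t):f(x,t)=x\}$ contains a continuum that meets both $D\times\{0\}$ and $D\times\{1\}$.
\item \emph{Elementary continuum theory} \cite{Nadler}. In a compact metric space, every neighborhood of a component contains a clopen neighborhood of it, and a Hausdorff limit of compact connected sets is connected. Every nonempty relatively open subset of a continuum contains a continuum.
\end{itemize}

The first lemma is a one-parameter form of Lebesgue's covering theorem.

\begin{lemma}\label{lem:cover}
Let $m\ge1$ and $D=\{x\in\R^m:|x|\le1/\sqrt2\}$. Let $E_1,\dots,E_p$ be closed subsets of $D\times[0,1]$ that cover it. Suppose that every connected subset of every $E_i$ projects to a subset of $D$ of diameter at most $1$. Then some $m+1$ of the sets $E_i$ contain a common continuum.
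\end{lemma}

\begin{proof}
By Jung's theorem, each component of $E_i$ projects into an open ball of radius $1/\sqrt2$. So does some clopen neighborhood of that component in $E_i$. By compactness, $E_i$ is a finite \emph{disjoint} union of compact pieces, each projecting into an open ball of radius $1/\sqrt2$. List the pieces of all the $E_i$ as $P_1,\dots,P_N$, and let $q_1,\dots,q_N$ be the centers of the corresponding balls. After moving the centers slightly, we may assume that any $m$ or fewer of them are linearly independent.

For small $\varepsilon>0$, the open $\varepsilon$-neighborhood of each $P_\alpha$ still projects into its ball. Let $(\varphi_\alpha)$ be a partition of unity on $D\times[0,1]$ subordinate to these neighborhoods, and put
\[
 f(x,t)=\sum_\alpha\varphi_\alpha(x,t)\,(x-q_\alpha)=x-\sum_\alpha\varphi_\alpha(x,t)\,q_\alpha .
\]
This map takes values in $D$. Browder's theorem gives a continuum $L_\varepsilon$, meeting $D\times\{0\}$ and $D\times\{1\}$, on which $\sum_\alpha\varphi_\alpha q_\alpha=0$. By linear independence, at least $m+1$ of the $\varphi_\alpha$ are nonzero at each point of $L_\varepsilon$. So each point of $L_\varepsilon$ is within $\varepsilon$ of at least $m+1$ pieces.

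Let $L$ be a Hausdorff limit of the $L_\varepsilon$ along a sequence $\varepsilon\to0$. It meets both ends of the cylinder, so it is a continuum. Each of its points lies in at least $m+1$ pieces. These pieces come from different sets $E_i$, since the pieces of one $E_i$ are disjoint. Thus $L$ is covered by the finitely many closed sets $\bigcap_{i\in I}E_i$ with $|I|=m+1$. One of them has nonempty interior relative to $L$, and therefore contains a continuum.
\end{proof}

From now on, $O_1,\dots,O_k$ are open independent subsets of $\R^d$ with dense union. Their closures $F_i=\overline{O_i}$ cover $\R^d$. For a set $I$ of colors put $F_I=\bigcap_{i\in I}F_i$. For $K\subset\R^d$ define the open set
\[
 \Delta(K)=\{z:\ |z-a|<1<|z-b|\text{ for some }a,b\in K\}.
\]

\begin{lemma}\label{lem:cross}
If $K\subset F_i$ is connected, then $\Delta(K)\cap F_i=\varnothing$. In particular, $K$ has diameter at most $1$.
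\end{lemma}

\begin{proof}
If the open set $\Delta(K)$ meets $F_i$, then it contains a point $z\in O_i$. By connectedness, some $w\in K$ has $|w-z|=1$. The open set $O_i+(w-z)$ contains the point $w\in\overline{O_i}$, so it meets $O_i$. This contradicts independence. Finally, if $a,b\in K$ and $|a-b|>1$, then $a\in\Delta(K)\cap F_i$, which we have just excluded.
\end{proof}

An \emph{$m$-sphere} is a round sphere in an $(m+1)$-dimensional affine subspace of $\R^d$. We call it \emph{large} if its radius exceeds $1/\sqrt2$. Let $\Sigma$ be a large $m$-sphere, $m\geq1$, with center $o$ and radius $r$, and let $y\in\Sigma$. Then $\Sigma\cap S(y)$ is an $(m-1)$-sphere with
\begin{equation}\label{eq:section}
 \text{center}\quad \frac1{2r^2}\,o+\Bigl(1-\frac1{2r^2}\Bigr)y
 \qquad\text{and squared radius}\quad 1-\frac1{4r^2}>\frac12 .
\end{equation}
So it is again large, and its center lies strictly between $o$ and $y$.

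In the next two lemmas, $M$ is either $\R^d$ or a large sphere, and $\dim M=m+1\ge2$. Call $y\in M$ an \emph{$I$-point of $M$} if every neighborhood of $y$ contains a continuum lying in $M\cap F_I$. An $I$-point belongs to the closed set $F_I$.

\begin{lemma}\label{lem:point}
Suppose that $M\subset\bigcup_{i\in J}F_i$. Let $H$ be an open hemisphere of a large $m$-sphere $\Sigma\subset M$. Then $H$ contains an $I$-point of $M$ for some $I\subset J$ with $|I|=m+1$.
\end{lemma}

\begin{proof}
Let $\Sigma$ have center $o$ and radius $r$, and let $o+rn$ be the pole of $H$. Let $V$ be the $m$-dimensional linear space parallel to the equator of $H$, and let $D=\{x\in V:|x|\le1/\sqrt2\}$. Since $r>1/\sqrt2$, the points
\[
 \Phi(x,0)=o+x+\sqrt{r^2-|x|^2}\;n\qquad(x\in D)
\]
form a compact subset $C$ of $H$. We extend $\Phi$ to a map $D\times[0,1]\to M$.

If $M=\R^d$, put $\Phi(x,t)=\Phi(x,0)+tn$. Otherwise let $c$ be the center of $M$, and let $\Pi$ be the two-dimensional orthogonal complement of $V$ in the linear span of $M-c$. The vector $o-c$ is orthogonal to $V$ and to $n$. Hence $\Phi(x,0)=c+x+w(x)$ with $0\ne w(x)\in\Pi$. Put $\Phi(x,t)=c+x+R_tw(x)$, where $R_t$ is the rotation of $\Pi$ through the angle $t$.

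In both cases $\Phi$ is continuous and injective. Orthogonal projection to $V$ shows that
\[
 |\Phi(x,t)-\Phi(x',t')|\ge|x-x'| .
\]
By Lemma~\ref{lem:cross}, the sets $\Phi^{-1}(F_i)$, $i\in J$, therefore satisfy the hypotheses of Lemma~\ref{lem:cover} on $D\times[0,\delta]$, after rescaling the last coordinate. This holds for every $\delta\in(0,1]$. We obtain a set $I\subset J$ of size $m+1$ and a continuum $K_\delta\subset F_I\cap\Phi(D\times[0,\delta])$. Passing to a subcontinuum, we may assume that $K_\delta$ has diameter less than $\delta$. Along a suitable sequence $\delta\to0$, the set $I$ is constant and the $K_\delta$ converge to a point of $C$. This is the required $I$-point.
\end{proof}

\begin{lemma}\label{lem:drop}
Suppose that $M\subset\bigcup_{i\in J}F_i$, and let $y$ be an $I$-point of $M$. Then
\[
 M\cap S(y)\subset\bigcup_{i\in J\setminus I}F_i .
\]
\end{lemma}

\begin{proof}
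Let $X$ be the closed set on the right. Take a continuum $K\subset M\cap F_I$ and distinct points $a,b\in K$. Lemma~\ref{lem:cross} gives $M\cap\Delta(K)\subset X$.

The sets $M\cap S(a)$ and $M\cap S(b)$ are $m$-spheres with different centers. This is clear if $M=\R^d$, and follows from \eqref{eq:section} otherwise. Since $m\ge1$, the points $z\in M\cap S(a)$ with $|z-b|\ne1$ are dense in $M\cap S(a)$. Such a point can be moved within $M$, by an arbitrarily small amount towards or away from $a$, so that $|z-a|-1$ and $|z-b|-1$ have opposite signs. It is therefore in the closure of $M\cap\Delta(K)$. Hence $M\cap S(a)\subset X$.

We can choose $K$, and so $a$, arbitrarily close to $y$. As $a\to y$ in $M$, the spheres $M\cap S(a)$ converge to $M\cap S(y)$. Since $X$ is closed, the lemma follows.
\end{proof}

\section{The lower bound}\label{sec:bound}

\begin{proposition}\label{prop:count}
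Let $d\ge2$. If $k$ open independent sets have dense union in $\R^d$, then $k\ge d(d+3)/2$.
\end{proposition}

\begin{proof}
We keep the notation of Section~\ref{sec:top}.

\medskip\noindent\emph{Step 1: a hemisphere that misses $d$ colors.}
Apply Lemma~\ref{lem:point} with $M=\R^d$ and $\Sigma=S$. It gives a set $I_0$ of $d$ colors and a continuum $K\subset F_{I_0}$. Choose distinct points $a,b\in K$. By Lemma~\ref{lem:cross}, $|a-b|\le1$. Put
\[
 \Sigma_1=\{z:|z-a|^2+|z-b|^2=2\},\qquad \ell(z)=|z-b|^2-|z-a|^2 .
\]
Then $\Sigma_1$ is a $(d-1)$-sphere with center $o_1=(a+b)/2$ and squared radius $1-|a-b|^2/4\ge3/4$, so it is large. The function $\ell$ is affine and nonconstant, and $\ell(o_1)=0$. Thus
\[
 W=\{z\in\Sigma_1:\ell(z)>0\}
\]
is an open hemisphere of $\Sigma_1$. Every $z\in W$ satisfies $|z-a|<1<|z-b|$. By Lemma~\ref{lem:cross},
\begin{equation}\label{eq:W}
 W\cap F_i=\varnothing\qquad(i\in I_0).
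\end{equation}

\medskip\noindent\emph{Step 2: descent through spheres of neighbors.}
Put $M_1=\R^d$ and $J_1=\{1,\dots,k\}$. For $j=1,\dots,d-1$ we will choose a point $y_j\in\Sigma_j\cap W$ and a set $I_j\subset J_j\setminus I_0$ of size $d-j+1$. We then put
\[
 M_{j+1}=M_j\cap S(y_j),\qquad \Sigma_{j+1}=\Sigma_j\cap S(y_j),\qquad J_{j+1}=J_j\setminus I_j .
\]
The following properties will hold for $1\le j\le d$.
\begin{enumerate}
\item[(a)] $M_j$ is $\R^d$ or a large sphere, and $\dim M_j=d-j+1$.
\item[(b)] $\Sigma_j\subset M_j\cap\Sigma_1$ is a large $(d-j)$-sphere. Its center $o_j$ satisfies $\ell(o_j)\ge0$, with strict inequality if $j\ge2$.
\item[(c)] $M_j\subset\bigcup_{i\in J_j}F_i$.
\end{enumerate}
They hold for $j=1$. Suppose they hold for some $j\le d-1$.

The set $\Sigma_j\cap W$ contains an open hemisphere $H$ of $\Sigma_j$. For $j=1$ take $H=W$. For $j\ge2$, the affine function $\ell$ is at least $\ell(o_j)>0$ on some hemisphere of $\Sigma_j$.

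By Lemma~\ref{lem:point} with $m=d-j$, the hemisphere $H$ contains an $I_j$-point $y_j$ of $M_j$, for some $I_j\subset J_j$ with $|I_j|=d-j+1$. Since $y_j\in W\cap F_{I_j}$, equation \eqref{eq:W} shows that $I_j\cap I_0=\varnothing$.

Now $M_{j+1}$ and $\Sigma_{j+1}$ are large spheres of the required dimensions. This follows from \eqref{eq:section}, except for $M_2$, which is a unit sphere. By \eqref{eq:section}, the center $o_{j+1}$ lies strictly between $o_j$ and $y_j$. As $\ell(o_j)\ge0$ and $\ell(y_j)>0$, we get $\ell(o_{j+1})>0$. This proves (a) and (b) for $j+1$, and Lemma~\ref{lem:drop} gives (c).

\medskip\noindent\emph{Step 3: one more color.}
The sphere $\Sigma_d$ consists of two points, and $\ell$ is positive at their midpoint. So one of them, say $z$, lies in $W\cap M_d$. By (c), $z\in F_i$ for some $i\in J_d$. By \eqref{eq:W}, $i\notin I_0$. The sets $I_0,I_1,\dots,I_{d-1},\{i\}$ are therefore pairwise disjoint, and
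\[
 k\ge d+\bigl(d+(d-1)+\dots+2\bigr)+1=\frac{d(d+3)}2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
A proper measurable $k$-coloring gives a weak coloring. Proposition~\ref{prop:dense} then gives $k$ open independent sets with dense union, and Proposition~\ref{prop:count} gives $k\ge d(d+3)/2$. Hence $\chi_m(\R^d)\ge d(d+3)/2$. By the transfer theorem, the same bound holds for $\chi(\R^d)$.
\end{proof}

\end{document}
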